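# Balanced Influences and the Power of Randomized Query Algorithms

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove two new limits on how much randomness helps in computing a total Boolean function $f$.

The first is $\deg(f)\le 6\,\mathrm{as}^*(f)\,\mathrm R(f)$, where $\mathrm{as}^*(f)$ is the largest average sensitivity of a restriction of $f$. It implies that every function in $\mathsf{AC}^0$ satisfies $\mathrm D(f)=\widetilde O(\mathrm R(f)^2)$. This exponent is optimal, so the largest gap between deterministic and randomized query complexity in $\mathsf{AC}^0$ is quadratic. The best exponent known for arbitrary functions is $2.943$, due to Kothari (2026).

The second is $\deg(f)\le 9\,\mathrm R(f)^{3/2}$ for every monotone $f$. For these functions it improves Kothari's exponent of $1.943$. It also extends the $\Omega(n^{2/3})$ lower bound of O'Donnell, Saks, Schramm, and Servedio (2005) to all monotone functions of degree $\Omega(n)$, with no symmetry assumption.

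Both bounds come from a topological construction of hard distributions. For any nonconstant monomial of $f$, there is a product distribution under which $f$ is unbiased and the variables of the monomial share all of the influence equally.

## 1 Introduction

Let $f\colon\{0,1\}^n\to\{0,1\}$ be a total function. Its *deterministic query complexity* $\mathrm D(f)$ is the number of input bits that a deterministic algorithm must read in the worst case to compute it. Its *randomized query complexity* $\mathrm R(f)$ is the same quantity for randomized algorithms that succeed with probability at least $\frac23$ on every input. How far apart can these be?

Nisan [Nis91] proved that
$$\mathrm D(f)=O\big(\mathrm R(f)^3\big).\tag{1}$$
The largest known gap is quadratic. Up to logarithmic factors, it was first attained by the pointer functions of Ambainis et al. [ABB+17]. It is also attained by the recent functions that separate $\mathrm R$ from certificate complexity [BK26, AIK26]; see also [Pab26].

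The route to improving (1) goes through $\deg(f)$, the degree of the real multilinear polynomial that represents $f$. An argument of Midrijānis [Mid04] gives
$$\mathrm D(f)\le 3\deg(f)\,\mathrm R(f).\tag{2}$$
Huang's theorem [Hua19] implies $\deg(f)=O(\mathrm R(f)^2)$, which recovers (1). Kothari [Kot26] recently broke the cubic barrier by showing
$$\deg(f)=O\big(\mathrm R(f)^{1.943}\big),\qquad\text{and hence}\qquad \mathrm D(f)=O\big(\mathrm R(f)^{2.943}\big).\tag{3}$$

One obstacle to further progress is that we have few general ways of finding hard input distributions. For example, the direct product theorem of Ben-David and Blais [BB25] determines the cost of many copies of $f$ from the cost of one copy on its hardest distribution. That distribution is specified only as a maximizer. In this paper we construct a hard distribution from the polynomial of $f$.

### 1.1 An Optimal Derandomization Theorem

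The *average sensitivity* $\mathrm{as}(f)$ is the expected number of coordinates whose flip changes $f(x)$, for a uniformly random $x$. Let $\mathrm{as}^*(f)$ be its maximum over all restrictions of $f$. Our first result says that a randomized algorithm can beat the degree by at most this factor.

**Theorem 1 (Degree Theorem).** *Every function $f\colon\{0,1\}^n\to\{0,1\}$ satisfies*
$$\deg(f)\le 6\,\mathrm{as}^*(f)\,\mathrm R(f)\qquad\text{and}\qquad \mathrm D(f)\le 18\,\mathrm{as}^*(f)\,\mathrm R(f)^2 .$$

Small circuits of bounded depth have small average sensitivity, and so do their restrictions.

**Corollary 2 (Derandomization Theorem for $\mathsf{AC}^0$).** *Fix $d\ge2$. If $f$ is computed by an unbounded fan-in circuit of depth $d$ and size $S\ge2$, then*
$$\deg(f)=O\big((\log S)^{d-1}\,\mathrm R(f)\big)\qquad\text{and}\qquad \mathrm D(f)=O\big((\log S)^{d-1}\,\mathrm R(f)^2\big).$$

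These bounds should be read in three ranges.

- **Polylogarithmic average sensitivity.** Here $\mathrm D(f)=\widetilde O(\mathrm R(f)^2)$, where $\widetilde O$ hides powers of $\log n$. The function of Ben-David and Kothari [BK26] is in $\mathsf{AC}^0$ and matches this bound (Section 6), so the exponent is optimal.
- **Intermediate average sensitivity.** Theorem 1 improves on (3) whenever $\mathrm{as}^*(f)\le \mathrm R(f)^{0.94}$. It also shows that any function with $\mathrm D(f)\ge \mathrm R(f)^{2+\epsilon}$ has a restriction of average sensitivity $\Omega(\mathrm R(f)^{\epsilon})$.
- **Arbitrary functions.** Since $\mathrm{as}^*(f)\le 3\,\mathrm R(f)$, we get a proof of $\deg(f)\le18\,\mathrm R(f)^2$ that does not use Huang's theorem. We do not improve (3) for arbitrary functions, and the question for them remains open.

### 1.2 Monotone Functions

The classical example of a randomized speedup is the balanced binary AND–OR tree on $n$ variables. It is monotone, has degree $n$, and can be evaluated with $O(n^{0.754})$ queries [Sni85, SW86].

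O'Donnell, Saks, Schramm, and Servedio [OSSS05] proved a lower bound of $\Omega(n^{2/3})$ for nonconstant monotone functions that are invariant under a transitive group of permutations of the variables. Without symmetry, (3) gives only $\Omega(\deg(f)^{0.514})$. We obtain the exponent $\frac23$ for all monotone functions.

More generally, let $\mathrm{alt}(f)$ be the largest number of times that $f$ changes value along an increasing path from $0^n$ to $1^n$.

**Theorem 3 (Monotone Degree Theorem).** *Every function $f\colon\{0,1\}^n\to\{0,1\}$ satisfies*
$$\deg(f)\le 9\,\mathrm{alt}(f)\,\mathrm R(f)^{3/2}.$$
*In particular, every monotone $f$ satisfies $\mathrm R(f)\ge(\deg(f)/9)^{2/3}$.*

The best exponent $c$ in $\deg(f)=O(\mathrm R(f)^c)$ for monotone functions therefore lies between $1.326$ and $1.5$. Theorem 3 also gives an $\Omega(n^{2/3})$ lower bound for every monotone function with an odd number of accepted inputs, since such a function has degree $n$. (For the special case of monotone graph properties, a stronger bound was recently proved by Sun and Wang [SW26].)

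### 1.3 Balanced Distributions

Under a product distribution $\mu$, the *influence* $\mathrm{Inf}_i^\mu(f)$ is the probability that resampling the $i$th bit changes $f$. Let $\mathrm I^\mu(f)=\sum_i \mathrm{Inf}_i^\mu(f)$.

The inequality of [OSSS05] says that querying a variable adds at most its influence to an algorithm's success probability. It gives a good lower bound when $f$ is unbiased and no variable has much more than its share of the influence. In [OSSS05], symmetry makes all the influences equal. Our main lemma says that a nonzero coefficient has the same effect, if each bit may have its own bias.

**Lemma 4 (Balancing Lemma).** *Let $M\subseteq[n]$ be nonempty, and suppose that $\prod_{i\in M}x_i$ has a nonzero coefficient in the polynomial of $f\colon\{0,1\}^n\to\{0,1\}$. Then there is a product distribution $\mu$ such that*
$$\Pr_{x\sim\mu}[f(x)=1]=\tfrac12\qquad\text{and}\qquad \mathrm{Inf}_i^\mu(f)=\begin{cases}\mathrm I^\mu(f)/|M|& i\in M,\\ 0& i\notin M.\end{cases}$$

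**Motivation.** The lemma asks us to solve $|M|$ equations in $|M|$ unknown biases. We count the solutions with signs. This count does not change under a continuous deformation of the system, as long as no solution touches the boundary of the cube. We deform the system into one that has exactly one solution near each accepted input, with sign given by the parity of that input. The count is then the coefficient of the monomial, up to sign.

**Related ideas.** The signed count of accepted inputs is the invariant that Rivest and Vuillemin [RV76] used to prove deterministic lower bounds. Topological methods for such bounds were introduced by Kahn, Saks, and Sturtevant [KSS84]. Here the invariant produces a distribution, so it applies to randomized algorithms.

**Hard distributions.** Following [BB25], let $\overline{\overline{\mathrm R}}{}^{\mu}_\gamma(f)$ be the least expected cost of an algorithm with success probability at least $\gamma$. Both the cost and the success probability are averaged over $x\sim\mu$ and the algorithm's coins.

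**Theorem 5 (Hard Distribution Theorem).** *For every nonconstant $f\colon\{0,1\}^n\to\{0,1\}$ there is a product distribution $\mu$ such that for all $\gamma\in[\frac12,1]$,*
$$\overline{\overline{\mathrm R}}{}^{\mu}_\gamma(f)\ \ge\ \Big(\gamma-\frac12\Big)\frac{\deg(f)}{\mathrm I^\mu(f)}.$$

One distribution works for every success probability, so the bound can be used in all regimes of the direct product theorem. Let $\mathrm R_{\gamma^t}(f^t)$ be the worst-case cost of computing $t$ copies of $f$ with overall success probability $\gamma^t$. Theorem 1 of [BB25] states that $\mathrm R_{\gamma^t}(f^t)=\Omega\big(t\max_\mu\overline{\overline{\mathrm R}}{}^{\mu}_\gamma(f)\big)$ for all $\frac12<\gamma<1$ and $t\ge1$.

**Corollary 6.** *For every nonconstant $f$, every $\frac12<\gamma<1$, and every $t\ge1$,*
$$\mathrm R_{\gamma^t}(f^t)=\Omega\Big(t\,\big(\gamma-\tfrac12\big)\,\frac{\deg(f)}{\mathrm{as}^*(f)}\Big).$$

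### 1.4 Overview of the Other Proofs

The Balancing Lemma gives no control over the biases of $\mu$. To use Theorem 5, we therefore need bounds on $\mathrm I^\mu(f)$ that hold for every product distribution.

For Theorem 1, we write $\mu$ as a mixture of uniform distributions on subcubes.

For Theorem 3, we adapt an argument of O'Donnell and Servedio [OS07], who showed that a monotone function with a decision tree of depth $k$ has average sensitivity $O(\sqrt k)$. We correlate the function with the centered sum of the queried bits. Every term of this correlation is nonnegative, so it suffices that sensitive bits are queried with constant probability. This handles bounded error without a logarithmic loss.

## 2 Definitions and Foundations

### 2.1 Algorithms

A randomized algorithm is a distribution over deterministic decision trees. We assume that no tree queries a variable twice on one path. For a tree $T$, we write $T(x)$ for its output on $x$ and $Q_T(x)$ for the set of coordinates it queries. We write $x^B$ for $x$ with the coordinates in $B$ flipped, and $x^{i\to b}$ for $x$ with its $i$th coordinate set to $b$.

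We use two standard observations.

- **(A1)** Whether $i\in Q_T(x)$ does not depend on $x_i$. The runs on $x^{i\to0}$ and $x^{i\to1}$ are identical until $i$ is queried.
- **(A2)** Suppose that a randomized algorithm computes $f$ with error at most $\frac13$ on every input. If $f(x)\neq f(x^B)$, then $\Pr_T[Q_T(x)\cap B\ne\emptyset]\ge\frac13$. Indeed, a tree that avoids $B$ gives the same output on both inputs, while the two acceptance probabilities differ by at least $\frac13$.

By (A2), an input $x$ has at most $3\,\mathrm R(f)$ pairwise disjoint sets $B$ with $f(x)\ne f(x^B)$. In particular, $\mathrm{as}^*(f)\le 3\,\mathrm R(f)$.

### 2.2 Influences

For $p\in[0,1]^n$, let $\mu_p$ be the product distribution with $\Pr[x_i=1]=p_i$. Define
$$F(p)=\Pr_{x\sim\mu_p}[f(x)=1],\qquad \mathrm{piv}_i(p)=\Pr_{x\sim\mu_p}\big[f(x^{i\to0})\ne f(x^{i\to1})\big].$$
Both are polynomials in $p$, and
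$$\mathrm{Inf}_i^{\mu_p}(f)=2p_i(1-p_i)\,\mathrm{piv}_i(p).$$

The support of $\mu_p$ is a subcube. If all influences vanish, then $f$ is constant along every edge of this subcube. Hence
$$\mathrm I^{\mu_p}(f)=0\quad\Longrightarrow\quad F(p)\in\{0,1\}.\tag{4}$$

### 2.3 Signed Counts of Zeros

Let $H\colon[0,1]^m\to\mathbb R^m$ be continuous with no zero on the boundary of the cube. Its *Brouwer degree* at $0$ is an integer, which we denote by $\mathrm{ind}(H)$ to avoid confusion with polynomial degree. We use the following properties [Dei85, Chapter 1].

- **Existence.** If $\mathrm{ind}(H)\ne0$, then $H$ has a zero.
- **Homotopy invariance.** If $(s,p)\mapsto H_s(p)$ is continuous for $s\in[0,1]$ and no $H_s$ has a zero on the boundary, then $\mathrm{ind}(H_0)=\mathrm{ind}(H_1)$.
- **Counting.** Suppose that $H$ has finitely many zeros, and is continuously differentiable near each of them with nonsingular Jacobian. Then $\mathrm{ind}(H)$ is the sum of the signs of the Jacobian determinants at the zeros.

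## 3 Proof of the Degree Theorems

Besides the Balancing Lemma, which is proved in Section 4, we need three inequalities about influences. They are proved in Section 5. The first is a case of the two-function inequality of [OSSS05].

**Lemma 7.** *Let $\mu$ be a product distribution with $\Pr_\mu[f=1]=\frac12$. Every decision tree $T$ satisfies*
$$\Pr_{x\sim\mu}[T(x)=f(x)]-\frac12\ \le\ \sum_{i=1}^n\Pr_{x\sim\mu}[i\in Q_T(x)]\cdot\mathrm{Inf}_i^\mu(f).$$

**Lemma 8.** *Every product distribution $\mu$ satisfies $\mathrm I^\mu(f)\le\mathrm{as}^*(f)$.*

**Lemma 9.** *Every product distribution $\mu$ satisfies $\mathrm I^\mu(f)\le\frac32\,\mathrm{alt}(f)\sqrt{\mathrm R(f)}$.*

### 3.1 Proof of the Lower Bounds

*Proof of Theorem 5.* Let $M$ be the set of variables of a monomial of $f$ of maximum degree, and let $\mu$ be given by Lemma 4. By (4), $\mathrm I^\mu(f)>0$. Every influence is at most $\mathrm I^\mu(f)/\deg(f)$.

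Take any randomized algorithm with success probability at least $\gamma$ under $\mu$. Averaging Lemma 7 over its trees gives
$$\gamma-\frac12\ \le\ \frac{\mathrm I^\mu(f)}{\deg(f)}\ \mathop{\mathbb E}_{T,\ x\sim\mu}\big[\,|Q_T(x)|\,\big].\qquad\square$$

A worst-case algorithm is also an algorithm for $\mu$. Taking $\gamma=\frac23$, we find that every nonconstant $f$ has a product distribution $\mu$ with
$$\deg(f)\le 6\,\mathrm I^\mu(f)\,\mathrm R(f).\tag{5}$$
Theorems 1 and 3 are trivial for constant functions. For all other functions, (5) and Lemma 8 give the first inequality of Theorem 1, while (5) and Lemma 9 give Theorem 3. Corollary 6 follows from Theorem 5, Lemma 8, and the direct product theorem of [BB25].

### 3.2 Proof of the Derandomization Theorem

The second inequality of Theorem 1 follows from the first and (2). We include the argument of [Mid04] for (2).

On input $x$, the deterministic algorithm works in rounds. If the restriction of $f$ to the answers so far is constant, it outputs that constant. Otherwise it picks a maximum-degree monomial of this restriction and queries its set of variables $M$. Each round costs at most $\deg(f)$ queries.

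Consider one round, and fix all variables outside $M$ to their values in $x$. No other monomial of the current restriction contains $M$, so the coefficient of $\prod_{i\in M}x_i$ is unchanged. The resulting function of the variables in $M$ is therefore nonconstant, and some $B\subseteq M$ has $f(x^B)\ne f(x)$.

The sets $B$ from different rounds are disjoint. By (A2) there are at most $3\,\mathrm R(f)$ rounds. This proves (2) and completes the proof of Theorem 1. $\square$

*Proof of Corollary 2.* Boppana [Bop97] showed that a function computed by a circuit of depth $d$ and size $S$ has average sensitivity $O((\log S)^{d-1})$. Restricting a circuit increases neither its size nor its depth, so the same bound holds for $\mathrm{as}^*(f)$. Now apply Theorem 1. $\square$

## 4 Proof of the Balancing Lemma

Set $p_i=0$ for every $i\notin M$, so that these variables have influence $0$. Fixing them to $0$ does not change the coefficient of $\prod_{i\in M}x_i$. We may therefore assume that $f$ is a function of $m=|M|$ variables whose top coefficient is nonzero. By Möbius inversion, this coefficient is $\sum_x(-1)^{m-|x|}f(x)$, where $|x|$ is the Hamming weight. Hence
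$$\sum_{x\in f^{-1}(1)}(-1)^{|x|}\ \ne\ 0.\tag{6}$$

**The family of maps.** For $p\in[0,1]^m$, let
$$\Delta(p)=\min_{x\in f^{-1}(1)}\|p-x\|_1 .$$
For $s\in[0,1]$, define
$$v_{s,i}(p)=2p_i(1-p_i)\big((1-s)\,\mathrm{piv}_i(p)+s\big),$$
$$G_s(p)=(1-s)\Big(F(p)-\frac12\Big)+s\Big(\frac14-\Delta(p)\Big).$$
Let $H_s\colon[0,1]^m\to\mathbb R^m$ have coordinates
$$H_s(p)_i=v_{s,i}(p)-\frac1m\sum_{j=1}^m v_{s,j}(p)+G_s(p).$$
This is continuous in $(s,p)$. The coordinates of $H_s(p)$ sum to $mG_s(p)$, so
$$H_s(p)=0\iff G_s(p)=0\ \text{ and }\ v_{s,1}(p)=\dots=v_{s,m}(p).\tag{7}$$
Since $v_{0,i}(p)=\mathrm{Inf}_i^{\mu_p}(f)$, a zero of $H_0$ is exactly what the lemma asks for. It suffices to show that $\mathrm{ind}(H_0)$ is defined and nonzero.

**There are no zeros on the boundary.** Suppose that $H_s(p)=0$ and $p_j\in\{0,1\}$ for some $j$. Then $v_{s,j}(p)=0$, so (7) gives $v_{s,i}(p)=0$ for all $i$.

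If $s=0$, all influences vanish, and (4) gives $F(p)\in\{0,1\}$. This contradicts $G_0(p)=0$.

If $s>0$, the factor $(1-s)\,\mathrm{piv}_i(p)+s$ is positive. So $p_i(1-p_i)=0$ for all $i$, and $p$ is a vertex of the cube. There are two cases.

- If $f(p)=1$, then $F(p)=1$ and $\Delta(p)=0$, so $G_s(p)>0$.
- If $f(p)=0$, then $F(p)=0$ and $\Delta(p)\ge1$, so $G_s(p)<0$.

Both contradict (7). By homotopy invariance, $\mathrm{ind}(H_0)=\mathrm{ind}(H_1)$.

**The zeros of $H_1$.** By (7), $p$ is a zero of $H_1$ exactly when $\Delta(p)=\frac14$ and the numbers $p_i(1-p_i)$ are all equal.

Let $p$ be such a point. Choose $x\in f^{-1}(1)$ with $\|p-x\|_1=\frac14$, and put $y_i=|p_i-x_i|$. Then $y_i\le\frac14$ and $p_i(1-p_i)=y_i(1-y_i)$. The function $y(1-y)$ is injective on $[0,\frac14]$, so the $y_i$ are all equal, and their common value is $\frac1{4m}$.

Conversely, take any $x\in f^{-1}(1)$, and let $p^{(x)}$ be the point of the cube with $|p^{(x)}_i-x_i|=\frac1{4m}$ for all $i$. It is at distance $\frac14$ from $x$ and at distance at least $\frac34$ from every other vertex, so it is a zero. Thus $H_1$ has exactly one zero for each accepted input.

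**Their signs.** Near $p^{(x)}$, use the coordinates $y_i=p_i$ if $x_i=0$, and $y_i=1-p_i$ if $x_i=1$. This change of coordinates has determinant $(-1)^{|x|}$. In a neighbourhood of $p^{(x)}$ we have $\Delta=\sum_j y_j$, and so
$$(H_1)_i=2y_i(1-y_i)-\frac1m\sum_{j}2y_j(1-y_j)+\frac14-\sum_j y_j .$$
This expression is smooth and does not depend on $x$. Let $J$ be the $m\times m$ all-ones matrix. The Jacobian with respect to $y$ at the zero is
$$\Big(2-\frac1m\Big)\Big(\mathrm{Id}-\frac1mJ\Big)-J .$$
It has eigenvalue $-m$ on the all-ones vector, and eigenvalue $2-\frac1m>0$ on the orthogonal complement. Its determinant is therefore negative.

It follows that the Jacobian determinant with respect to $p$ at $p^{(x)}$ has sign $-(-1)^{|x|}$. By the counting property and (6),
$$\mathrm{ind}(H_0)=\mathrm{ind}(H_1)=-\sum_{x\in f^{-1}(1)}(-1)^{|x|}\ne0 .$$
Hence $H_0$ has a zero. $\square$

## 5 Influence Inequalities

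### 5.1 Influences and Success Probability

*Proof of Lemma 7.* This is the hybrid argument of [OSSS05]. Draw $x,y\sim\mu$ independently, and let $i_1,\dots,i_\tau$ be the coordinates that $T$ queries on $x$, in order. For $0\le t\le\tau$, let $z^t$ agree with $y$ on $i_1,\dots,i_t$ and with $x$ elsewhere. In particular, $z^0=x$.

Condition on the leaf that $x$ reaches. The unqueried bits of $x$ and all bits of $y$ remain independent with their original distributions, so $z^\tau$ has distribution $\mu$. Since $f$ is unbiased under $\mu$, we get $\Pr[T(x)=f(z^\tau)]=\frac12$. Therefore
$$\Pr[T(x)=f(x)]-\frac12\ \le\ \Pr[f(z^0)\ne f(z^\tau)]\ \le\ \sum_{t\ge1}\Pr\big[t\le\tau\text{ and }f(z^{t-1})\ne f(z^t)\big].$$

Now condition on $x$ reaching a given internal node at depth $t-1$, labelled $i$. For the same reason, $z^{t-1}$ has distribution $\mu$. The string $z^t$ is obtained from it by replacing the $i$th bit with the independent sample $y_i$. The conditional probability that $f(z^{t-1})\ne f(z^t)$ is therefore $\mathrm{Inf}^\mu_i(f)$. Summing over all internal nodes gives the lemma. $\square$

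### 5.2 Influences and Restrictions

*Proof of Lemma 8.* Let $\mu=\mu_p$. Choose a random restriction $\rho$, independently for each coordinate, as follows. With probability $2\min\{p_i,1-p_i\}$, leave $x_i$ free. Otherwise, fix it to $0$ if $p_i\le\frac12$ and to $1$ if $p_i>\frac12$. Filling the free coordinates with uniform bits produces a sample from $\mu_p$.

Whether coordinate $i$ is sensitive depends only on the other coordinates. It is therefore independent of whether $i$ is free, and
$$\mathop{\mathbb E}_\rho\big[\mathrm{as}(f|_\rho)\big]=\sum_i2\min\{p_i,1-p_i\}\,\mathrm{piv}_i(p)\ \ge\ \sum_i2p_i(1-p_i)\,\mathrm{piv}_i(p)=\mathrm I^\mu(f).$$
The left side is at most $\mathrm{as}^*(f)$. $\square$

### 5.3 Influences and Alternation

*Proof of Lemma 9.* Let $\mu=\mu_p$, $a=\mathrm{alt}(f)$, and $k=\mathrm R(f)$. Let $A(x)$ be the largest number of times that $f$ changes value along an increasing path from $0^n$ to $x$. Then $0\le A(x)\le a$. Extending a path by one edge shows that
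$$A(x^{i\to1})-A(x^{i\to0})\ \ge\ \mathbf 1\big[f(x^{i\to0})\ne f(x^{i\to1})\big].\tag{8}$$

Draw $T$ from an optimal randomized algorithm for $f$, and independently draw $x\sim\mu$. Set
$$Z=\sum_{i\in Q_T(x)}(x_i-p_i).$$
Taken in query order, the summands are martingale differences. There are at most $k$ of them, and each has conditional variance at most $\frac14$. Hence $\mathbb E[Z]=0$ and $\mathbb E[Z^2]\le k/4$. By Cauchy–Schwarz,
$$\mathbb E[A(x)Z]=\mathbb E\Big[\Big(A(x)-\frac a2\Big)Z\Big]\ \le\ \frac a2\cdot\frac{\sqrt k}2.\tag{9}$$

For a lower bound, expand $Z$ and average the $i$th term over $x_i$ first. By (A1), this gives
$$\mathbb E[A(x)Z]=\sum_i p_i(1-p_i)\,\mathop{\mathbb E}_x\Big[\Pr_T[i\in Q_T(x)]\cdot\big(A(x^{i\to1})-A(x^{i\to0})\big)\Big].$$
By (8), the quantity inside each expectation is nonnegative. By (8) and (A2), it is at least $\frac13$ whenever $i$ is sensitive at $x$. Therefore
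$$\mathbb E[A(x)Z]\ \ge\ \frac13\sum_ip_i(1-p_i)\,\mathrm{piv}_i(p)=\frac16\,\mathrm I^\mu(f).$$
Comparing with (9) gives $\mathrm I^\mu(f)\le\frac32a\sqrt k$. $\square$

## 6 Tightness of the Bounds

### 6.1 The Quadratic Gap in $\mathsf{AC}^0$

**Proposition 10.** *For infinitely many $r$, there is a total function $f$ with a circuit of depth $4$ and size $r^{O(1)}$ such that $\mathrm R(f)=O(r\log r)$ and $\mathrm D(f)=\Omega(r^2)$.*

*Proof.* Take the function of Ben-David and Kothari [BK26]. They prove that it has randomized complexity $O(r\log r)$ and certificate complexity $\Omega(r^2)$. Certificate complexity is at most $\mathrm D(f)$, so it remains only to give a circuit.

Their function has $2r^2$ candidates. Each candidate $c$ is associated with $2r-1$ lists of $r$ symbols and with numbers $Y^c_1,\dots,Y^c_{2r-1}$. The symbols and numbers are written in binary in the input. Put $Y^c_0=0$. The function accepts if some candidate $c$ meets the following two conditions for every $j$:

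- $Y^c_{j-1}\le Y^c_j<r$;
- the $j$th list of $c$ begins with $Y^c_j-Y^c_{j-1}$ blanks, followed by the name of $c$.

For fixed $c$ and $j$, these conditions are an OR of conjunctions of literals, one for each of the at most $r^2$ admissible values of $(Y^c_{j-1},Y^c_j)$. Taking an AND over $j$ and an OR over $c$ gives a circuit of depth $4$ and polynomial size. $\square$

### 6.2 The Dependence on Depth

The factor $(\log S)^{d-1}$ in the degree bound of Corollary 2 cannot be replaced by $(\log S)^{o(d)}$.

**Proposition 11.** *For every fixed $d\ge2$ and infinitely many $S$, there is a monotone function $f$ with a circuit of depth $d$ and size at most $S$ such that $\deg(f)=\Omega\big((\log S)^{0.246(d-1)}\,\mathrm R(f)\big)$.*

*Proof.* Let $w$ be a power of $2$, and let $f$ be the balanced binary AND–OR tree on $n=w^{d-1}$ variables. Then $\deg(f)=n$ and $\mathrm R(f)=O(n^{0.754})$ [SW86], so $\deg(f)/\mathrm R(f)=\Omega(w^{0.246(d-1)})$.

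Cut the tree into $d-1$ layers of subtrees with $w$ inputs each. Every such subtree has a monotone DNF and a monotone CNF of size at most $2^w$. Use DNFs and CNFs in alternate layers, and merge adjacent gates of the same type. The result is a circuit of depth $d$ and size $2^{O(w)}$. $\square$

### 6.3 Limits of the Method

Benjamini, Schramm, and Wilson [BSW05] constructed functions that are unbiased under the uniform distribution and can be evaluated while reading each bit with probability $\widetilde O(n^{-1/2})$. They also constructed monotone functions for which this probability is $\widetilde O(n^{-1/3})$.

These exponents match the ones our argument gives for arbitrary and for monotone functions. Going further seems to require using more about the distribution than that it makes $f$ unbiased and spreads out the influences. It remains open whether $\mathrm D(f)=\widetilde O(\mathrm R(f)^2)$ for all total functions, and whether the AND–OR tree has the largest gap between $\deg(f)$ and $\mathrm R(f)$.

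## References

- **[ABB+17]** A. Ambainis, K. Balodis, A. Belovs, T. Lee, M. Santha, and J. Smotrovs. Separations in query complexity based on pointer functions. *Journal of the ACM*, 2017.
- **[AIK26]** A. Ambainis, J. Iraids, and M. Kokainis. Near-optimal separations of certificate complexity from randomized and quantum query complexity. arXiv:2609.11664, 2026.
- **[BB25]** S. Ben-David and E. Blais. Direct product theorems for randomized query complexity. *FOCS*, 2025.
- **[BK26]** S. Ben-David and R. Kothari. Randomized query complexity can beat certificate complexity. arXiv:2609.15063, 2026.
- **[Bop97]** R. Boppana. The average sensitivity of bounded-depth circuits. *Information Processing Letters*, 1997.
- **[BSW05]** I. Benjamini, O. Schramm, and D. B. Wilson. Balanced Boolean functions that can be evaluated so that every input bit is unlikely to be read. *STOC*, 2005.
- **[Dei85]** K. Deimling. *Nonlinear Functional Analysis*. Springer, 1985.
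- **[Hua19]** H. Huang. Induced subgraphs of hypercubes and a proof of the Sensitivity Conjecture. *Annals of Mathematics*, 2019.
- **[Kot26]** R. Kothari. Deterministic vs. randomized query complexity. arXiv:2612.04325, 2026.
- **[KSS84]** J. Kahn, M. Saks, and D. Sturtevant. A topological approach to evasiveness. *Combinatorica*, 1984.
- **[Mid04]** G. Midrijānis. Exact quantum query complexity for total Boolean functions. arXiv:quant-ph/0403168, 2004.
- **[Nis91]** N. Nisan. CREW PRAMs and decision trees. *SIAM Journal on Computing*, 1991.
- **[OS07]** R. O'Donnell and R. Servedio. Learning monotone decision trees in polynomial time. *SIAM Journal on Computing*, 2007.
- **[OSSS05]** R. O'Donnell, M. Saks, O. Schramm, and R. Servedio. Every decision tree has an influential variable. *FOCS*, 2005.
- **[Pab26]** C. Pabbaraju. Optimal unambiguous DNFs and Alon–Saks–Seymour. arXiv:2608.02533, 2026.
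- **[RV76]** R. Rivest and J. Vuillemin. On recognizing graph properties from adjacency matrices. *Theoretical Computer Science*, 1976.
- **[Sni85]** M. Snir. Lower bounds on probabilistic linear decision trees. *Theoretical Computer Science*, 1985.
- **[SW86]** M. Saks and A. Wigderson. Probabilistic Boolean decision trees and the complexity of evaluating game trees. *FOCS*, 1986.
- **[SW26]** X. Sun and C. Wang. An $\Omega(n^{3/2})$ randomized query lower bound for monotone graph properties. arXiv:2612.06110, 2026.
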